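# The Limits of Change Point Inference in High-Dimensional Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately change points can be located in a generalized linear model whose dimension $p$ is proportional to the sample size $n$. The covariates are Gaussian and the likelihood is log-concave with bounded curvature. The regression vectors have no structure, so they cannot be estimated consistently. We show that the change points can still be located to within $O(1)$ samples, and we compute the exact limit of the minimax risk. It is the risk of a two-sided random walk experiment determined by one fixed point equation. A method based on a single convex fit attains this limit without knowing the number of change points or the signal strengths. Its confidence sets have asymptotically exact coverage and minimal size. For a known covariance and a Gaussian prior, it also reproduces the Bayes posterior in total variation. The minimax results hold for every limit of $n/p$ if the covariance is known, and for every limit above $1$ if it is unknown. This threshold is sharp: below it, no estimator is uniformly consistent in the logistic model.

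## 1 Introduction

Data collected over a long period are seldom described by one regression model. When the model changes at unknown times, we want to estimate those times and to know how far the estimates can be trusted. For a fixed number of covariates, both questions have classical answers. The estimation error stays bounded as the sample grows, and its law is governed by a two-sided random walk (Hinkley, 1970; Ritov, 1990; Bai, 1997). This paper gives the corresponding answers when the number of covariates is comparable to the number of samples.

We observe independent pairs $(y_i,x_i)\in\mathbb R\times\mathbb R^p$ from the generalized linear model (GLM)
$$y_i\mid x_i\sim f\big(\cdot\mid x_i^\top\beta^{(\Psi_i)}\big),\qquad i\in[n].\tag{1}$$
Here $f$ is a known density or mass function, and $\Psi_i=\ell$ for $\eta_{\ell-1}\le i<\eta_\ell$, where $1=\eta_0<\eta_1<\dots<\eta_L=n+1$. The number of change points $d=L-1$, their locations $\eta=(\eta_1,\dots,\eta_d)$ and the signals $\beta^{(1)},\dots,\beta^{(L)}$ are unknown.

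**Linear regression with change points.** For sparse signals, near-optimal localization rates and limit distributions are available (Rinaldo et al., 2021; Xu et al., 2024). Gao and Wang (2022) require only the changes to be sparse. For a dense change, the best rate we know of is that of Cho and Li (2025), extended to heavy tails by Cho and Li (2026). With a well-conditioned covariance and a change of constant size, their error is of order $\sqrt p$, up to iterated logarithms.

**Logistic regression with change points.** Wang et al. (2023) treat sparse GLMs. For general signals with $n/p\to\delta$, Arpino et al. (2025) analyze an approximate message passing algorithm. Arpino and Venkataramanan (2026) analyze a sample-weighted empirical risk minimization (ERM) method, Weighted ERM, and their paper is our starting point. Both works characterize the error of the proposed method after division by $n$, and construct a posterior from the method's Gaussian description.

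**Challenges in the high-dimensional setting.** These results leave open how small the error can be, which method achieves it, and what the true posterior looks like. The classical and sparse theories rely on consistent estimates of the signals, which do not exist when $n/p$ is bounded. The remaining uncertainty about the signals therefore enters the answer at first order, and so does uncertainty about the covariance.

**Main contributions.**

1. We give a method, Held-out ERM, that recovers $L$ and locates all change points with error $O_{\mathbb P}(1)$, and we find its limit law (Theorem 1). A variant has error $O_{\mathbb P}(1)$ for an unknown increasing link and arbitrary i.i.d. noise (Proposition 2(a)).
2. We compute the exact asymptotic minimax risk over all estimators, for known and for unknown covariance, and show that Held-out ERM attains it (Theorem 2).
3. For logistic regression with unknown covariance, we show that the minimax error drops from order $n$ to order $1$ as $\delta$ crosses $1$ (Theorem 2 and Proposition 2(b)).
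4. We obtain confidence sets with exact limiting coverage and minimal expected size (Theorem 3), and a total variation approximation of the exact Bayes posterior (Theorem 4).

**Example: Linear model with change points.** Arpino and Venkataramanan (2026, Section 3.3) study a linear model with $\delta=4$ and change points at $0.1n$ and $0.3n$. They show that Weighted ERM with uniform-prior weights returns approximately $0.300n$ and $0.649n$. The first two segments contain only $0.4p$ and $0.8p$ samples, so one might suspect that a large error is unavoidable. By Theorem 1, both change points can be found to within a bounded number of samples, even with an unknown covariance. With probability bounded away from zero, both are found exactly.

## 2 Methodology

Let $X\in\mathbb R^{n\times p}$ have independent rows $x_i\sim\mathsf N(0,\Sigma/n)$, let $B=[\beta^{(1)},\dots,\beta^{(L)}]$, and put $\delta_n=n/p$. We treat two cases together:
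$$\chi=0:\ \Sigma\text{ is known and }S=\Sigma;\qquad \chi=1:\ \Sigma\text{ is unknown and }S=X^\top X.$$
Let $H=XS^{-1}X^\top$ and $s(z,y)=\partial_z\log f(y\mid z)$, and let $G$ denote a standard normal variable.

**Smoothed likelihood and loss.** For $v>0$, define
$$f_v(y\mid\omega)=\mathbb Ef(y\mid\omega+\sqrt vG),\qquad g_v(\omega,y)=\partial_\omega\log f_v(y\mid\omega),$$
$$M_v(z,y)=\sup_\omega\Big\{-\log f_v(y\mid\omega)-\frac{(z-\omega)^2}{2v}\Big\}.$$
For $0<v\le\gamma$, let $J(v,\gamma)=\mathbb E\,g_v(\omega,Y)^2$, where $\omega\sim\mathsf N(0,\gamma-v)$ and $Y\sim f_v(\cdot\mid\omega)$. Given $\Gamma\succ0$ in $\mathbb R^{L\times L}$, positive $w_1,\dots,w_L$ with sum at most $1$, and $\delta>\chi$, let $V(\Gamma,w,\delta)$ be the solution of
$$V^{-1}=\Gamma^{-1}+(\delta-\chi)\big(D(V)^{-1}-\chi V\big)^{-1},\qquad D(V)=\operatorname{diag}\big(w_\ell J(V_{\ell\ell},\Gamma_{\ell\ell})\big).\tag{2}$$
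Proposition 1 shows that it is well defined. It will be the covariance of the error in predicting $B^\top x_i$.

**Held-out ERM.** The method has one parameter $\epsilon>0$ and three steps.

*Step 1: pilot.* Let $P$ consist of every $\lceil n^{1/4}\rceil$-th index, starting from a uniformly random offset. Put $\phi(y)=\mathbb 1\{s(0,y)>0\}$. For $A\subset[n]$, let $\phi_A\in\mathbb R^n$ have entries $\phi(y_i)\mathbb 1\{i\in A\}/|A|$.

Cut $P$ into $\lceil\log n\rceil$ consecutive blocks of nearly equal size. Split block $j$ into its odd and even elements $A_j,A_j'$, and put $Q_{jk}=n\,\phi_{A_j}^\top H\phi_{A_k'}$. Flag block $j$ if
$$Q_{j-1,j-1}+Q_{j+1,j+1}-Q_{j-1,j+1}-Q_{j+1,j-1}>n^{-1/8}.$$
Group flagged blocks whose indices differ by at most two, and pick one sample index from each group. These indices are the pilot locations $\tilde\eta_\ell$, and $\hat L-1$ is their number.

Let $j_\ell$ be the middle block of the $\ell$th estimated segment, and put $\hat\Omega_{\ell k}=(Q_{j_\ell j_k}+Q_{j_kj_\ell})/2$. With $\mu(z)=\mathbb E[\phi(y)\mid z]$ and $a(\gamma)=\mathbb E[G\mu(\sqrt\gamma G)]$, define $\hat\Gamma$ by $\Omega(\hat\Gamma)=\hat\Omega$, where
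$$\Omega(\Gamma)_{\ell k}=\Big(1-\frac\chi{\delta_n}\Big)a(\Gamma_{\ell\ell})\,a(\Gamma_{kk})\frac{\Gamma_{\ell k}}{\sqrt{\Gamma_{\ell\ell}\Gamma_{kk}}}.\tag{3}$$

*Step 2: fit.* Hold out the windows $W_\ell=\{i\notin P:|i-\tilde\eta_\ell|\le\epsilon n\}$. Let $\hat I_\ell$ consist of the indices in the $\ell$th estimated segment that are more than $\epsilon n$ from every pilot location. Put $\hat V=V(\hat\Gamma,(|\hat I_\ell|/n)_\ell,\delta_n)$ and
$$\hat B=\operatorname*{argmin}_{\tilde B}\ \sum_{\ell}\sum_{i\in\hat I_\ell}M_{\hat V_{\ell\ell}}\big(x_i^\top\tilde\beta^{(\ell)},y_i\big)+\frac1{2\delta_n}\operatorname{tr}\big(\hat\Gamma^{-1}\tilde B^\top S\tilde B\big),\qquad \hat Z=X\hat B.\tag{4}$$

*Step 3: posterior.* For $i\in W_\ell$, put
$$\hat\xi_i=\log f_{\hat V_{\ell\ell}}(y_i\mid\hat Z_{i\ell})-\log f_{\hat V_{\ell+1,\ell+1}}(y_i\mid\hat Z_{i,\ell+1}).$$
Output $\hat\Pi=\bigotimes_\ell\hat\Pi_\ell$, where $\hat\Pi_\ell(k)\propto\exp\sum_{i\in W_\ell,\,i<k}\hat\xi_i$ for $|k-\tilde\eta_\ell|\le\epsilon n$. If some step is ill defined, output an arbitrary point mass.

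The objective in (4) is smooth and strongly convex. The loss $M_v$ is the optimal loss of Advani and Ganguli (2016) and Aubin et al. (2020). For $\chi=1$, the penalty comes from Zellner's (1986) $g$-prior. The pilot is a whitened and subsampled relative of the quadratic scans of Cho and Li (2025, 2026). Qian et al. (2024) advocate scoring change points out of sample.

## 3 Asymptotic characterization

### 3.1 Preliminaries and notation

For a matrix $A$, we write $A_i$ for its $i$th row, viewed as a column vector, and $A_I$ for the rows indexed by $I$. The norm $\|\cdot\|$ is the Euclidean or operator norm, and $e_\ell$ is a standard basis vector. Convergence in distribution is written $\Rightarrow$. We measure location error by $\|\hat\eta-\eta\|_\infty$. This equals the Hausdorff distance whenever it is less than half the smallest spacing.

### 3.2 Setting

**Model assumptions.** The number $L\ge2$ is fixed, $\Sigma\succ0$, and $B$ and $\eta$ are deterministic unless stated otherwise. As $n\to\infty$,
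$$\delta_n\to\delta\in(\chi,\infty),\qquad\Gamma_n:=\tfrac1nB^\top\Sigma B\to\Gamma\succ0,\qquad\eta/n\to\alpha,$$
where $0=\alpha_0<\alpha_1<\dots<\alpha_L=1$. This is the scaling of Arpino and Venkataramanan (2026).

**Assumption 1 (Regularity of the likelihood).** For each possible response $y$, the function $z\mapsto\log f(y\mid z)$ is finite, concave and nonconstant, and its derivative is $K$-Lipschitz.

This covers logistic and probit regression, and linear regression with Gaussian, logistic or Huber noise density.

Let $w^\epsilon_\ell$ be $\alpha_\ell-\alpha_{\ell-1}$ reduced by $\epsilon$ for each change point adjacent to segment $\ell$. We assume $2\epsilon<\min_\ell(\alpha_\ell-\alpha_{\ell-1})$ and write $V_\epsilon=V(\Gamma,w^\epsilon,\delta)$. In particular, $V_0$ corresponds to using all the data.

### 3.3 Theory for the linear model

For Gaussian noise of variance $\sigma^2$, we have $f_v(\cdot\mid\omega)=\mathsf N(\omega,\sigma^2+v)$ and $J=1/(\sigma^2+v)$. The loss $M_v(z,y)$ is $(y-z)^2/2\sigma^2$ plus a constant, so (4) is a ridge regression.

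Take $L=2$, $\alpha_1=1/2$, $\Gamma=I$ and $\sigma=1$. Then $V_0=vI$, and (2) reads
$$\frac1v=1+\frac{\delta-\chi}{2(1+v)-\chi v}.$$
The results below say that, on each side of the true change point, the log-posterior of the optimal method behaves as a random walk. Its steps are distributed as $\Delta G-\Delta^2/2$, with $\Delta\sim\mathsf N(0,2(1-v)/(1+v))$ independent of $G$.

An oracle that knows $B$ has $v=0$ and $\operatorname{Var}\Delta=2$. At $\delta=4$, a known covariance gives $v=\sqrt2-1$ and $\operatorname{Var}\Delta\approx0.83$. An unknown covariance gives $v=\sqrt6-2$ and $\operatorname{Var}\Delta\approx0.76$. The dimension shrinks the effective jump, but only by a constant factor.

### 3.4 Theory for the general case

**Proposition 1.** *Under Assumption 1, equation (2) has exactly one solution with $0\prec V\preceq\Gamma$. It satisfies $V\prec\Gamma$ and is continuous in $(\Gamma,w,\delta)$.*

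**The limit experiment.** Fix $0\prec V\prec\Gamma$. Independently for each $\ell\in[d]$ and $i\in\mathbb Z$, draw $\omega\sim\mathsf N(0,\Gamma-V)$ in $\mathbb R^L$. Then draw $y$ from $f_{V_{\ell\ell}}(\cdot\mid\omega_\ell)$ if $i<0$, and from $f_{V_{\ell+1,\ell+1}}(\cdot\mid\omega_{\ell+1})$ if $i\ge0$. Put
$$\xi_{\ell,i}=\log f_{V_{\ell\ell}}(y\mid\omega_\ell)-\log f_{V_{\ell+1,\ell+1}}(y\mid\omega_{\ell+1}).$$
Define two-sided walks by $\Xi_\ell(0)=0$ and $\Xi_\ell(i+1)-\Xi_\ell(i)=\xi_{\ell,i}$. Finally, define a random probability on $\mathbb Z^d$ by
$$\Pi_V(u)\propto\exp\sum_{\ell=1}^d\Xi_\ell(u_\ell).\tag{5}$$

**Theorem 1 (Limit law).** *In the setting of Section 3.2, $\mathbb P(\hat L=L)\to1$ and*
$$\hat\Pi(\eta+\cdot)\Rightarrow\Pi_{V_\epsilon}\quad\text{in }\ell^1(\mathbb Z^d).$$

Let $\rho:\{0,1,\dots\}\to[0,1]$ be nondecreasing and nonconstant. Let $\hat\eta$ minimize $b\mapsto\sum_k\rho(\|b-k\|_\infty)\hat\Pi(k)$, and charge it loss $1$ if $\hat L\ne L$. Put
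$$R(V)=\mathbb E\min_{b\in\mathbb Z^d}\sum_u\rho(\|b-u\|_\infty)\,\Pi_V(u).$$
Choose $r_n\to0$ with $\sqrt n\,r_n\to\infty$, and let
$$\Theta_n=\big\{(\Sigma,B,\eta):\ \|\Gamma_n-\Gamma\|+\|\eta/n-\alpha\|\le r_n\big\}.$$
If $\chi=0$, then $\Sigma$ is a given matrix. If $\chi=1$, it ranges over all matrices with condition number at most $\kappa_n$. Here $\kappa_n\to\infty$ is arbitrary, and $\kappa_n=\infty$ is allowed.

**Theorem 2 (Exact minimax risk).** *Under Assumption 1, for every $\delta>\chi$,*
$$\lim_{n\to\infty}\ \inf_{\check\eta}\ \sup_{\Theta_n}\mathbb E\rho(\|\check\eta-\eta\|_\infty)\;=\;R(V_0)\;=\;\lim_{\epsilon\to0}\ \lim_{n\to\infty}\ \sup_{\Theta_n}\mathbb E\rho(\|\hat\eta-\eta\|_\infty).$$
*The infimum is over all estimators, including those that know $L$, $\Gamma$ and $\alpha$.*

For example, the best achievable probability of finding every change point exactly converges to $\mathbb E\max_u\Pi_{V_0}(u)\in(0,1)$. The next result shows that a bounded error does not depend on Assumption 1, and that the condition $\delta>\chi$ is sharp.

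**Proposition 2.**

*(a) Drop Assumption 1, and let $y_i=q(x_i^\top\beta^{(\Psi_i)},\varepsilon_i)$ with an unknown link $q$ and i.i.d. noise of unknown law. Run Step 1 with any bounded $\phi$ for which $a(\Gamma_{\ell\ell})\ne0$ for all $\ell$. (If $q$ is strictly increasing in its first argument, $\phi=\tanh$ works.) Skip the computation of $\hat\Gamma$ and $\hat B$, and in Step 3 use*
$$\hat\xi_i=n\,\phi(y_i)\big[H(\phi_{\hat I_\ell}-\phi_{\hat I_{\ell+1}})\big]_i-\tfrac12\big(\hat\Omega_{\ell\ell}-\hat\Omega_{\ell+1,\ell+1}\big).$$
*Then $\mathbb P(\hat L=L)\to1$, and every mode of $\hat\Pi$ is within $O_{\mathbb P}(1)$ of $\eta$.*

*(b) Let $\Sigma$ be unknown and $p\ge n+L$. Suppose that, when $\Gamma_n=\Gamma$, the response has the same marginal law in segments $\ell$ and $\ell+1$. This always holds in the logistic and probit models, and it holds in any model with $\Gamma_{\ell\ell}=\Gamma_{\ell+1,\ell+1}$. Fix the other change points and two admissible values $k<k'$ of $\eta_\ell$. Then every estimator satisfies*
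$$\sup\mathbb P\big(|\check\eta_\ell-\eta_\ell|\ge(k'-k)/2\big)\ge\tfrac12,$$
*where the supremum is over $\eta_\ell\in\{k,k'\}$ and all $(\Sigma,B)$ with $\Gamma_n=\Gamma$.*

Verzelen and Gassiat (2018) found a related obstruction to estimating the signal-to-noise ratio when the covariance is unknown.

**Proof outline for Theorems 1 and 2.** We first put a Gaussian prior on the whitened signals. Rotating the held-out rows shows that the posterior of finitely many vectors $B^\top x_i$ is asymptotically Gaussian. An integration by parts identifies its covariance as the solution of (2), and shows that the posterior mean nearly minimizes (4). A coupling transfers this to deterministic signals, which gives Theorem 1.

For the lower bound, we reveal each change point up to a window of fixed length. The responses in these windows then form a truncated copy of the limit experiment. When $\Sigma$ is unknown, we also construct a prior on $(\Sigma,B)$ under which $X$ carries almost no information beyond its column space.

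## 4 Uncertainty quantification

For $\lambda\in(0,1)$, let $\hat{\mathcal S}_\lambda=\{k:\hat\Pi(k)>\lambda\}$, and put
$$\operatorname{cover}_\lambda(V)=\mathbb P(\Pi_V(0)>\lambda),\qquad\operatorname{size}_\lambda(V)=\mathbb E\,\#\{u:\Pi_V(u)>\lambda\}.$$

**Theorem 3 (Optimal confidence sets).** *Consider the setting of Theorem 2.*

*(a) Fix $\vartheta\in(0,1)$, and let $\hat\lambda$ be the smallest $\vartheta$-quantile of $\Pi_V(0)$, computed at $(\hat\Gamma,\hat V)$. Then $\mathbb P(\eta\in\hat{\mathcal S}_{\hat\lambda})\to1-\vartheta$, uniformly over $\Theta_n$.*

*(b) For fixed $\lambda$, the coverage and expected size of $\hat{\mathcal S}_\lambda$ converge, uniformly over $\Theta_n$, to $\operatorname{cover}_\lambda(V_\epsilon)$ and $\operatorname{size}_\lambda(V_\epsilon)$. These tend to their values at $V_0$ as $\epsilon\to0$.*

*(c) If any confidence sets $\mathcal S_n$ satisfy $\liminf_n\inf_{\Theta_n}\mathbb P(\eta\in\mathcal S_n)\ge\operatorname{cover}_\lambda(V_0)$, then*
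$$\liminf_n\ \sup_{\Theta_n}\mathbb E|\mathcal S_n|\ge\operatorname{size}_\lambda(V_0).$$

The threshold $\hat\lambda$ is found by simulating (5). Conformal methods also give valid sets for a change point (Hore and Ramdas, 2026), and part (c) bounds their size in this model as well.

We finally compare $\hat\Pi$ with the exact posterior, which involves a $pL$-dimensional integral for each configuration.

**Theorem 4 (The exact posterior).** *Let Assumption 1 hold, let $\Sigma$ be known, and let $\delta>0$. Suppose that the rows of $\Sigma^{1/2}B$ are i.i.d. $\mathsf N(0,\delta_n\Gamma)$, and that $\eta$ is independent of $B$ and uniform over configurations with $d$ change points. Let $\Pi_n^*$ be the posterior of $\eta$ given $(X,y)$. Then*
$$\lim_{\epsilon\to0}\ \limsup_{n\to\infty}\ \mathbb E\|\hat\Pi-\Pi_n^*\|_1=0.$$

## 5 Discussion

In the proportional regime, change point inference reduces to a classical random walk problem. The dimension, the unknown signals and the unknown covariance act through the single matrix $V_0$.

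Two special cases of (2) are known. For one segment and $\chi=0$, it is the Bayes-optimal fixed point of Barbier et al. (2019) with a Gaussian prior. For one segment of the linear model and $\chi=1$, it gives the risk of the best equivariant predictor of Dicker (2013).

The theory has limitations. It assumes independent Gaussian covariates and a fixed number of segments of linear length. The optimality results need a known likelihood satisfying Assumption 1, and $\epsilon$ is sent to zero after $n$ grows. The minimax risk is taken over unstructured signals, so sparsity may allow a smaller risk. The pilot was tuned to simplify the proofs, and we have not studied its finite-sample behaviour.

## A Preliminaries for proofs

Constants $c$ do not depend on $n$ and may change from line to line. We write $\mathcal W_2$ for the Wasserstein distance. We use three standard facts.

**(F1)** Let $\nu$ have density $e^{-\Phi}$, with $\Phi-\|\cdot\|^2/2c$ convex. Then $\operatorname{Var}_\nu F\le c\,\mathbb E_\nu\|\nabla F\|^2$ (Brascamp and Lieb, 1976), and $\mathcal W_2^2(\nu',\nu)\le2c\operatorname{KL}(\nu'\|\nu)$ for all $\nu'$ (Otto and Villani, 2000). Applied to exponential tilts, the first inequality bounds the centred moment generating function of $\nu$ by $e^{c\|t\|^2/2}$.

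**(F2)** With probability at least $1-2e^{-nt^2/2}$, an $n\times p$ matrix with i.i.d. $\mathsf N(0,1/n)$ entries has all singular values within $\sqrt{p/n}+t$ of $1$ (Davidson and Szarek, 2001).

**(F3)** For $r>0$ and any real $Z$ independent of $G$,
$$\tfrac{d}{dr}\mathbb E\operatorname{Var}(Z\mid\sqrt rZ+G)=-\mathbb E\big[\operatorname{Var}(Z\mid\sqrt rZ+G)^2\big]$$
(Guo et al., 2011).

**Canonical form.** Put $U=XS^{-1/2}$ and $C=S^{1/2}B$, so that $Z:=XB=UC$ and $H=UU^\top$. If $\chi=0$, then $U$ has i.i.d. $\mathsf N(0,1/n)$ entries. If $\chi=1$, then $U$ is a uniformly distributed orthonormal $p$-frame, independent of $S$. In both cases $U$ is independent of $C$, its law is invariant under left and right rotations, and $C^\top C/n=\Gamma_n+O_{\mathbb P}(n^{-1/2})$.

**Lemma A.1.** *Let Assumption 1 hold, and let primes denote derivatives in the first argument.*

*(a) If $Y\sim f(\cdot\mid z)$, then $s(z,Y)$ is centred and $\mathbb Ee^{ts(z,Y)}\le e^{Kt^2/2}$. Also $\operatorname{KL}(f(\cdot\mid z)\|f(\cdot\mid z'))\le K(z-z')^2/2$, so $z\mapsto f(\cdot\mid z)$ is Lipschitz in total variation.*

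*(b) Under the law proportional to $f(y\mid z)\mathsf N(\omega,v)(dz)$,*
$$\mathbb Es=g_v,\qquad\mathbb Ez=\omega+vg_v,\qquad\operatorname{Var}z=v+v^2g_v',\qquad\operatorname{Cov}(z,s)=vg_v'.$$
*Moreover $0\le-g_v'\le K/(1+Kv)$, and $J(v,\gamma)=-\mathbb Eg_v'(\omega,Y)$ is continuous.*

*(c) $M_v(\cdot,y)$ is convex with $K$-Lipschitz derivative. It satisfies $M_v'(\omega+vg_v(\omega,y),y)=-g_v(\omega,y)$ and $|M_v'+s|\le K\sqrt v$.*

*(d) For bounded $v$, $|\log f_v(y\mid\omega)-\log f(y\mid z)|\le c\,(1+(\omega-z)^2+s(z,y)^2)$.*

*(e) The function $a$ in (3) is positive, continuous and strictly increasing.*

*Proof.* Assumption 1 gives
$$ts(z,y)-Kt^2/2\le\log f(y\mid z+t)-\log f(y\mid z)\le ts(z,y).\tag{6}$$

(a) Exponentiate the lower bound and integrate against $f(\cdot\mid z)$. This bounds the moment generating function, which forces $\mathbb Es=0$. Averaging the lower bound itself then bounds the divergence, and Pinsker's inequality gives the last claim.

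(b) The four identities follow by differentiating in $\omega$. Write the tilted density as $e^{-\Phi}$. Integration by parts gives $1=\mathbb E[(z-\mathbb Ez)(\Phi'(z)-\Phi'(\mathbb Ez))]$. The slopes of $\Phi'$ lie in $[1/v,1/v+K]$, so $v/(1+Kv)\le\operatorname{Var}z\le v$. This is the bound on $g_v'$.

The law of total variance gives $v=\mathbb E[v+v^2g_v']+v^2J$. Continuity of $J$ follows because $g_v'$ is bounded and continuous in $(v,\omega)$, and $f_v(\cdot\mid\omega)$ is continuous in total variation.

(c) The map $\omega\mapsto\omega+vg_v$ has derivative in $[1/(1+Kv),1]$. So the supremum defining $M_v(z,y)$ is attained at the unique $\omega$ with $\omega+vg_v=z$. Hence $M_v'=-g_v$ and $M_v''=-g_v'/(1+vg_v')\in[0,K]$. By (b), $g_v$ is the average of $s$ under a law with mean $z$ and variance at most $v$, which gives the last bound.

(d) Put $t=\omega-z+\sqrt vG$ in (6). Average the exponential of the upper bound, and apply Jensen's inequality to the lower bound.

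(e) Let $A=\{y:s(0,y)>0\}$. By concavity, $f(y\mid\cdot)$ is strictly increasing on $(-\infty,0]$ for $y\in A$, and nonincreasing on $[0,\infty)$ for $y\notin A$. So $\mu(z)=\mathbb P(Y\in A\mid z)$ is nondecreasing.

Suppose that $A$ were null. Then (a) would give $s(0,y)=0$ almost everywhere, so $f(\cdot\mid z)\le f(\cdot\mid0)$ by (6). Both are densities, so they would be equal for every $z$, contrary to Assumption 1. Hence $\mu$ is nonconstant.

Now $\psi(t)=\mu(t)-\mu(-t)$ is continuous, nondecreasing and nonconstant, with $\psi(0)=0$. Also $a(\gamma)=\mathbb E[G\psi(\sqrt\gamma G);G>0]$. If $a(\gamma)=a(\gamma')$ with $\gamma<\gamma'$, then $\psi$ is invariant under a nontrivial dilation and is therefore zero, a contradiction. ∎

**Lemma A.2.** *Let $A$ be a random $m\times k$ matrix with $k$ fixed. Suppose that $(OA,\zeta)$ has the law of $(A,\zeta)$ for every orthogonal $O$. Then $(A,\zeta)$ has the law of $(N(N^\top N)^{-1/2}(A^\top A)^{1/2},\zeta)$, where $N$ is an independent standard Gaussian $m\times k$ matrix. In particular, $\mathbb E[\|A_i\|^4\mid A^\top A]\le c\|A^\top A/m\|^2$.*

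*If moreover $(A^\top A/m,\zeta)\Rightarrow(\mathsf K,\zeta_\infty)$ as $m\to\infty$, then any fixed number of rows converge, jointly with this pair, to vectors that are conditionally i.i.d. $\mathsf N(0,\mathsf K)$.*

*Proof.* Apply an independent uniform $O$ to the polar decomposition of $A$. The frame becomes uniform, as is $N(N^\top N)^{-1/2}$. Its entries have fourth moments at most $3/m^2$, and $N^\top N/m\to I$. ∎

**Lemma A.3.** *For each $n$, let $\zeta_1,\dots,\zeta_{m_n}$ be exchangeable, with $m_n\to\infty$ and $\sup_n\mathbb E\zeta_1^2<\infty$. Suppose that their finite-dimensional laws converge to those of an i.i.d. sequence with mean $-2t<0$. Then*
$$\lim_{k_0\to\infty}\limsup_n\mathbb P\big(\zeta_1+\dots+\zeta_k>-tk\text{ for some }k\ge k_0\big)=0.$$

*Proof.* The running averages $\bar\zeta_k$ form a reverse martingale. By Doob's inequality, the probability is at most $\mathbb E|\bar\zeta_{k_0}+2t|/t$. By uniform integrability, this converges to its value for the i.i.d. sequence, which vanishes as $k_0\to\infty$. ∎

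## B The nonlinear equation and the limit experiment

### B.1 Proof of Proposition 1

**Properties of $J$.** Let $z=\omega+\sqrt vG\sim\mathsf N(0,\gamma)$ and $Y\sim f(\cdot\mid z)$. Since $g_v(\omega,Y)=\mathbb E[s(z,Y)\mid\omega,Y]$, Jensen's inequality shows that $J$ is nonincreasing in $v$. It is positive, because $J(\gamma,\gamma)=\mathbb E(\mathbb E[z\mid Y])^2/\gamma^2$ and $\mathbb E[z\phi(Y)]>0$.

Next, $vJ$ is nondecreasing in $v$. Given $Y$, the variable $\omega$ is an observation of $z$ in Gaussian noise, with signal-to-noise ratio $r-1/\gamma$, where $r=1/v$. Let $e_Y(r)=\mathbb E[\operatorname{Var}(z\mid\omega,Y)\mid Y]$. The conditional variance is at most $1/r$, so (F3) gives $e_Y'\ge-e_Y/r$. Thus $re_Y(r)$ is nondecreasing in $r$, and $vJ=1-r\,\mathbb Ee_Y(r)$.

**A monotone map.** Put $\Lambda(V)=V-VD(V)V$ and $w_0=1-\sum_{\ell\ge1}w_\ell$. Let $\omega\sim\mathsf N(0,\Gamma-V)$, $z\sim\mathsf N(\omega,V)$ and $Y_\ell\sim f(\cdot\mid z_\ell)$. By Lemma A.1(b),
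$$\Lambda(V)=w_0V+\sum_\ell w_\ell\,\mathbb E\operatorname{Cov}(z\mid\omega,Y_\ell).$$
Reducing $V$ amounts to revealing an independent Gaussian part of $z-\omega$, so $\Lambda$ is monotone in the Loewner order. It is positive definite because $vJ<1$.

The Woodbury identity gives $\Lambda^{-1}=V^{-1}+(D^{-1}-V)^{-1}$. Hence (2) is equivalent to $T(V)=V$, where
$$T(V)^{-1}=\begin{cases}\Gamma^{-1}+\delta D(V),&\chi=0,\\ \delta^{-1}\Gamma^{-1}+(1-\delta^{-1})\Lambda(V)^{-1},&\chi=1.\end{cases}$$
Since $VD=I-\Lambda V^{-1}$, it is also equivalent to
$$\big(V-\chi VD(V)V\big)\Gamma^{-1}+\delta\,VD(V)=I.\tag{7}$$

**Existence.** The map $T$ is continuous and monotone, and $T(V)\prec\Gamma$. With $c_0=(\|\Gamma^{-1}\|+\delta K)^{-1}$, the bound $J\le K/(1+Kv)$ gives $T(c_0I)\succeq c_0I$. So the iterates started at $\Gamma$ decrease to a fixed point $V\succeq c_0I$.

**Uniqueness.** For $t\in(0,1)$, monotonicity of $vJ$ gives $D(tV)\preceq D(V)/t$, and hence $\Lambda(tV)\succeq t\Lambda(V)$. Therefore $T(tV)\succ tT(V)$. Let $V,V'$ be fixed points, and let $t$ be maximal with $tV\preceq V'$. If $t<1$, then $V'\succeq T(tV)\succ tV$, a contradiction. So $V\preceq V'$, and equality follows by symmetry. Continuity follows from uniqueness and the bounds $c_0I\preceq V\preceq\Gamma$. ∎

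### B.2 The limit experiment

We use three bounded, shift-invariant losses $\varrho(b,u)$, where $b$ is an action and $u\in\mathbb Z^d$:

- (L1) $b\in\mathbb Z^d$ and $\varrho=\rho(\|b-u\|_\infty)$.
- (L2) $b\subset\mathbb Z^d$ with $|b|\le1/\lambda$, and $\varrho=\mathbb 1\{u\notin b\}+\lambda|b|$.
- (L3) $b$ is a probability on $\mathbb Z^d$ and $\varrho=\|b-\mathbb 1_u\|_2^2$.

For a probability $\pi$ on $\mathbb Z^d$, let $h(\pi)=\min_b\sum_u\varrho(b,u)\pi(u)$, with minimizer $b(\pi)$. For (L1), ties are broken lexicographically. For (L2), $b(\pi)=\{\pi>\lambda\}$, and for (L3), $b(\pi)=\pi$. The function $h$ is shift invariant and Lipschitz on $\ell^1$.

For each loss, put $R(V)=\mathbb Eh(\Pi_V)$. Let $R_k(V)$ be the Bayes risk in the limit experiment when the changes occur at a uniform point of $\{0,\dots,k\}^d$.

**Lemma B.1.** *Let $0\prec V\prec\Gamma$.*

*(a) $\Pi_V$ is well defined, and its law on $\ell^1$ is continuous in $(\Gamma,V)$.*

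*(b) For every bounded $\psi\not\equiv0$, we have $\sum_u\psi(u)\Pi_V(u)\ne0$ almost surely. In particular, no $\Pi_V(u)$ has an atom.*

*(c) The map $\pi\mapsto b(\pi)$ is almost surely continuous at $\Pi_V$, and $\mathbb E\varrho(b(\Pi_V),0)=R(V)$.*

*(d) $R_k(V)\to R(V)$ as $k\to\infty$.*

*Proof.* (a) The vector $\omega$ has a density, and $f_v(y\mid\cdot)$ is analytic and nonconstant. So the steps $\xi_{\ell,i}$ have no atoms. They are square integrable by Lemma A.1(a,d). On each side, the drift away from $0$ is minus a positive Kullback–Leibler divergence, so (5) is summable. For continuity, the laws of the steps are continuous in $(\Gamma,V)$, and Lemma A.3 controls the tails.

(b) Take $d=1$ first. For each $j$, the sum is a positive multiple of $A_j+e^{\xi_j}B_j$, where
$$A_j=\sum_{u\le j}\psi(u)e^{\Xi(u)-\Xi(j)},\qquad B_j=\sum_{u>j}\psi(u)e^{\Xi(u)-\Xi(j+1)}.$$
The pair $(A_j,B_j)$ is independent of the atomless step $\xi_j$. So, up to a null set, a vanishing sum forces $A_j=0$ for all $j$, and hence $\psi\equiv0$. For general $d$, condition on the other walks and use induction. For the last claim, take $\psi=\mathbb 1_u-\lambda$.

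(c) For (L1), distinct actions have distinct loss functions, so (b) excludes ties. The expected loss tends to $\sup\rho$ as $b\to\infty$, and its minimum is smaller. So the minimizer is locally constant near $\Pi_V$. For (L2), the same holds because no $\Pi_V(u)$ equals $\lambda$. For (L3), there is nothing to prove.

Write $\Pi=\Pi_V$, and let $\mathbb E_u$ refer to the experiment with changes at $u$. Its likelihood ratio against $\mathbb E_0$ is $\Pi(u)/\Pi(0)$. Hence, for $F\ge0$,
$$\mathbb E_0[\Pi(u)F(\Pi(u+\cdot))]=\mathbb E_u[\Pi(0)F(\Pi(u+\cdot))]=\mathbb E_0[\Pi(-u)F(\Pi)].$$
Sum over $u$ with $F(\pi)=\varrho(b(\pi),0)$.

(d) Centred at the true $u$, the posterior is a copy of $\Pi_V$ conditioned on $\{0,\dots,k\}^d-u$. The distance from $u$ to the boundary of the box tends to infinity in probability. The claim follows because $h$ is bounded and Lipschitz. ∎

## C The posterior of the signals under a Gaussian prior

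Let $I_0,\dots,I_L$ be a deterministic partition of $[n]$ with $|I_\ell|/n\to w_\ell>0$, and put $m=|I_0|$. Let $U$ be as in the canonical form. Independently, let $C$ have the law $\nu_0$ with i.i.d. $\mathsf N(0,\delta_n\Gamma)$ rows, and put $Z=UC$.

The data $\mathcal D$ consist of $U$ and of responses $y_i\sim f(\cdot\mid Z_{i\ell})$ for $i\in I_\ell$, $\ell\ge1$. The rows in $I_0$ have no responses. We write $\langle\cdot\rangle$, or a bar, for expectation given $\mathcal D$. Put $s_i=s(Z_{i\ell},y_i)$ for $i\in I_\ell$, and $\operatorname{Gr}(A)=A_{I_0}^\top A_{I_0}/m$.

The posterior of $C$ has density $e^{-\Phi}$, with
$$\nabla\Phi=C(\delta_n\Gamma)^{-1}-U^\top\mathsf R,\qquad\mathsf R_{i\ell}=s_i\mathbb 1\{i\in I_\ell\}.$$
It satisfies (F1) with a bounded constant, and it does not depend on $U_{I_0}$. Integration by parts gives
$$\langle\nabla\Phi\rangle=0,\qquad\langle(C-\bar C)^\top\nabla\Phi\rangle=pI_L.\tag{8}$$

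**Proposition C.1.** *With $V=V(\Gamma,w,\delta)$, the following limits hold in probability.*

*(a) $\operatorname{Gr}([\bar Z,Z-\bar Z])\to\operatorname{diag}(\Gamma-V,V)$.*

*(b) For $I\subset I_0$ of fixed size, $\mathcal W_2\big(\operatorname{law}(Z_I\mid\mathcal D),\bigotimes_{i\in I}\mathsf N(\bar Z_i,V)\big)\to0$.*

*(c) For every $t_n\to0$,*
$$\frac1n\sum_{\ell\ge1}\sum_{i\in I_\ell}\ \sup_{|v-V_{\ell\ell}|\le t_n}\big(\bar s_i+M_v'(\bar Z_{i\ell},y_i)\big)^2\to0.$$

The proof is a cavity argument for log-concave posteriors, in the spirit of Barbier et al. (2022) and Sáenz and Sur (2026). It uses the two-copy device of Diaconis and Freedman (1984). Rotations of $I_0$ take the place of independence between rows, which fails when $\chi=1$.

*Proof.* Let $V_n=m^{-1}\sum_{i\in I_0}\operatorname{Cov}(Z_i\mid\mathcal D)$. The event $\mathcal E=\{\|U\|\le2+\delta^{-1/2}\}$ has probability tending to one. The variables $Z_i$ and $s_i$ have bounded fourth moments. So $V_n$ and the conditional covariances below are bounded in $L^2$.

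**Step 1: rows without responses.** Let $Z^1=Z$, let $Z^2$ be a conditionally independent posterior draw, and put $\Delta^j=Z^j-\bar Z$. On $\mathcal E$, (F1) shows that each entry of $\operatorname{Gr}(\Delta^j)$ has conditional variance at most $c/m$. It also bounds the conditional second moments of the entries of $(\Delta^1_{I_0})^\top\Delta^2_{I_0}$ by $cm$, and those of $\bar Z_{I_0}^\top\Delta^j_{I_0}$ by $c\|\bar Z\|_F^2=O_{\mathbb P}(n)$. Lemma A.2, applied to $Z$, gives $\operatorname{Gr}(Z)\to\Gamma$. Therefore
$$\operatorname{Gr}([\bar Z,\Delta^1,\Delta^2])=\operatorname{diag}(\Gamma-V_n,V_n,V_n)+o_{\mathbb P}(1).\tag{9}$$

Rotating $U_{I_0}$ from the left preserves the joint law. It rotates $[\bar Z,\Delta^1,\Delta^2]_{I_0}$ and leaves $V_n$ unchanged. Take any subsequence along which $V_n\Rightarrow V_\infty$. By Lemma A.2, the rows indexed by $I$ converge to vectors that are i.i.d. $\mathsf N(0,\operatorname{diag}(\Gamma-V_\infty,V_\infty,V_\infty))$ given $V_\infty$.

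Fix $t\in\mathbb R^{|I|\times L}$ and put $\varphi=\exp(-\operatorname{tr}(tV_nt^\top)/2)$. It follows that
$$\mathbb E\big|\langle e^{\mathrm i\,t\cdot\Delta^1_I}\rangle-\varphi\big|^2=\mathbb E\big[e^{\mathrm i\,t\cdot(\Delta_I^1-\Delta_I^2)}-2\varphi\cos(t\cdot\Delta_I^1)+\varphi^2\big]\to0.$$

Let $\mathcal K$ be the set of laws whose moment generating function is at most $e^{c\|t\|^2}$. On $\mathcal E$, both $\operatorname{law}(\Delta_I^1\mid\mathcal D)$ and $\mathsf N(0,V_n)^{\otimes I}$ lie in $\mathcal K$, by (F1). The set $\mathcal K$ is compact for $\mathcal W_2$. On it, convergence of characteristic functions on a countable dense set defines the same topology. Hence
$$\mathcal W_2\big(\operatorname{law}(\Delta^1_I\mid\mathcal D),\mathsf N(0,V_n)^{\otimes I}\big)=o_{\mathbb P}(1).\tag{10}$$

**Step 2: rows with responses.** Fix $i\in I_\ell$ and delete $y_i$ from the data. Mark the resulting objects with a tilde, and put $\omega=\mathbb E[Z_i\mid\tilde{\mathcal D}]$. Step 1 applies with $I_0\cup\{i\}$ in place of $I_0$. By (F1) and Lemma A.1(a),
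$$\mathbb E\|\bar C-\mathbb E[C\mid\tilde{\mathcal D}]\|_F^2\le c\,I(C;y_i\mid\tilde{\mathcal D})\le c\,\mathbb E\operatorname{KL}\big(f(\cdot\mid Z_{i\ell})\|f(\cdot\mid0)\big)\le c,$$
where $I(\cdot\,;\cdot\mid\cdot)$ is conditional mutual information. Together with (9), this gives $\tilde V_n-V_n=o_{\mathbb P}(1)$.

The law of $Z_i$ given $\mathcal D$ is its law given $\tilde{\mathcal D}$, tilted by $F(z_\ell)=f(y_i\mid z_\ell)/f(y_i\mid0)$. Consider the first two moments of $(z,s(z_\ell,y_i))$ under the tilted law. They are functions of the centred untilted law, of $\omega$, and of $\log F$.

Restrict to $\|\omega\|\le r$ and $|s(0,y_i)|\le r$. Then $\log F$ ranges over a compact subset of $C^1_{\rm loc}$, and $F(z)\le e^{r|z|}$. So these moments are continuous functions on a compact set, and hence uniformly continuous. Since $(\omega,s(0,y_i))$ is tight, (10) lets us replace the untilted law by $\mathsf N(\omega,\tilde V_n)$, with error $o_{\mathbb P}(1)$.

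Put $g'=g'_v(\omega_\ell,y_i)$ at $v=(\tilde V_n)_{\ell\ell}$. Lemma A.1(b) and Gaussian regression on $z_\ell$ give
$$\operatorname{Cov}(Z_i\mid\mathcal D)=\tilde V_n+g'\,\tilde V_ne_\ell e_\ell^\top\tilde V_n+o_{\mathbb P}(1),\qquad\operatorname{Cov}(Z_i,s_i\mid\mathcal D)=g'\,\tilde V_ne_\ell+o_{\mathbb P}(1).\tag{11}$$
At $v=0$ we set $g'=0$ and $J=0$. The right-hand sides remain continuous there, because $g'$ is bounded and $\tilde V_ne_\ell$ vanishes.

**Step 3: identifying the limit.** The second identity in (8) reads
$$\frac1n\big\langle(C-\bar C)^\top(C-\bar C)\big\rangle\Gamma^{-1}-\frac1p\sum_{\ell\ge1}\sum_{i\in I_\ell}\operatorname{Cov}(Z_i,s_i\mid\mathcal D)\,e_\ell^\top=I.\tag{12}$$
Consider the matrix multiplying $\Gamma^{-1}$. If $\chi=0$, it differs from $V_n$ by $o(1)$ in $L^1$, because the rows of $U_{I_0}$ are i.i.d. and independent of the posterior. If $\chi=1$, then $U^\top U=I$, so it equals $\frac mnV_n+\frac1n\sum_{i\notin I_0}\operatorname{Cov}(Z_i\mid\mathcal D)$.

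Multiply (12) by $\psi(V_n)$, with $\psi$ bounded and continuous, and take expectations. Rows within each $I_\ell$ are exchangeable, so (11) handles all terms. By Step 1, $(\tilde V_n,\omega,Z_i-\omega)$ has a conditionally Gaussian limit. Under this limit, $g'$ has conditional mean $-J((V_\infty)_{\ell\ell},\Gamma_{\ell\ell})$. Uniform integrability now gives
$$\mathbb E\Big[\psi(V_\infty)\Big\{\big(V_\infty-\chi V_\infty D(V_\infty)V_\infty\big)\Gamma^{-1}+\delta V_\infty D(V_\infty)-I\Big\}\Big]=0.$$
Since $\psi$ is arbitrary, $V_\infty$ solves (7) almost surely. That equation makes $V_\infty$ invertible, and (9) gives $V_\infty\preceq\Gamma$. By Proposition 1, $V_\infty=V$. Parts (a) and (b) follow from (9) and (10).

**Step 4: proof of (c).** Since $\tilde V_n\to V$, Step 2 also gives
$$\bar s_i=g_v(\omega_\ell,y_i)+o_{\mathbb P}(1),\qquad\bar Z_{i\ell}=\omega_\ell+vg_v(\omega_\ell,y_i)+o_{\mathbb P}(1),$$
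uniformly over $|v-V_{\ell\ell}|\le t_n$. By Lemma A.1(c), the $i$th summand tends to zero in probability. On $\mathcal E$ it is bounded, because $|M_v'+s|\le K\sqrt v$ and $|\bar s_i-s(\bar Z_{i\ell},y_i)|\le K\operatorname{Var}(Z_{i\ell}\mid\mathcal D)^{1/2}$. Exchangeability completes the proof. ∎

## D Proofs of main results

### D.1 The pilot

**Lemma D.1.** *Let $\phi$ be bounded, with $a(\Gamma_{\ell\ell})\ne0$ for all $\ell$. Then $\mathbb P(\hat L=L)\to1$, $\tilde\eta-\eta=o_{\mathbb P}(n)$ and $\hat\Omega-\Omega(\Gamma)=o_{\mathbb P}(1)$. Under Assumption 1, with $\phi$ as in Step 1, also $\hat\Gamma\to\Gamma$ in probability.*

*Proof.* Write $H=Z(C^\top C)^{-1}Z^\top+\tilde H$, and condition on $(C,Z,y)$. If $\chi=0$, then $n\tilde H$ is a standard Wishart matrix with $p-L$ degrees of freedom. If $\chi=1$, then $\tilde H$ is a uniform projection of rank $p-L$ within the orthogonal complement of the columns of $Z$. In both cases, the conditional variance of $u^\top\tilde Hu'$ is at most $c\|u\|^2\|u'\|^2/n$. This follows by polarization from the variance of a chi-squared or beta variable.

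Thus, for disjoint deterministic sets $A$ and $A'$,
$$n\,\phi_A^\top H\phi_{A'}=\Big(1-\chi\frac{p-L}{n-L}\Big)(Z^\top\phi_A)^\top\Big(\frac{C^\top C}n\Big)^{-1}(Z^\top\phi_{A'})+\mathrm{err},\qquad\mathbb E\,\mathrm{err}^2\le\frac{cn}{|A||A'|}.\tag{13}$$
Let $\pi_\ell(A)$ be the fraction of $A$ that lies in segment $\ell$. The vector $Z^\top\phi_A$ has variance at most $c/|A|$ and mean
$$\sum_\ell\pi_\ell(A)\,\frac{a((\Gamma_n)_{\ell\ell})}{(\Gamma_n)_{\ell\ell}^{1/2}}\,\Gamma_ne_\ell.$$
The sets $A_j,A_j'$ have size of order $n^{3/4}/\log n$. Chebyshev's inequality and a union bound therefore give
$$\max_{j,k}\big|Q_{jk}-\pi(A_j)^\top\Omega(\Gamma_n)\,\pi(A_k')\big|=o_{\mathbb P}(n^{-1/8}).$$

The function $a$ is continuous on $(0,\infty)$ for any bounded $\phi$, so $\Omega(\Gamma_n)$ has a positive definite limit. With high probability, block $j$ is therefore not flagged when blocks $j\pm1$ lie in one segment, and it is flagged when they lie wholly in different segments. So each change point produces exactly one group, within $O(n/\log n)$ of it.

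This proves the first three claims. By Lemma A.1(e), the map (3) has a continuous inverse near $\Omega(\Gamma)$, which proves the last. ∎

### D.2 Proof of Theorem 1

Define $I_\ell$ like $\hat I_\ell$, but with $\eta$ in place of $\tilde\eta$. Let $I_0$ be the remaining indices, and put $\hat I_0=\bigcup_\ell W_\ell$. Lemma D.1 and Proposition 1 give $|\hat I_\ell\triangle I_\ell|=o_{\mathbb P}(n)$ for $0\le\ell\le L$, and $\hat V\to V:=V_\epsilon$.

**Step 1: the Gram matrix of the held-out fits.** We claim that, in probability,
$$\frac1{|\hat I_0|}[\hat Z,Z-\hat Z]_{\hat I_0}^\top[\hat Z,Z-\hat Z]_{\hat I_0}\to\operatorname{diag}(\Gamma-V,V).\tag{14}$$

Replace $(U,C)$ by $(UO^\top,OC)$, with $O$ an independent uniform rotation. This changes none of $H$, $Z$ and $\hat Z$. We may therefore assume $C=F(C^\top C)^{1/2}$, with $F$ an independent uniform $L$-frame. Take an independent $N\sim\nu_0$ and put $C^\circ=F(N^\top N)^{1/2}$. Then $C^\circ\sim\nu_0$, and $Z^\circ=UC^\circ$ satisfies $\|Z-Z^\circ\|_F^2=o_{\mathbb P}(n)$.

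Generate responses $y_i^\circ$ from $Z^\circ$, each maximally coupled to $y_i$. By Lemma A.1(a), only $o_{\mathbb P}(n)$ of them differ from $y_i$. Let bars refer to the model $(U,C^\circ,y^\circ)$, to which Proposition C.1 applies.

In the variable $S^{1/2}\tilde B$, the objective (4) is strongly convex with a constant bounded away from zero. Let $\hat C$ be its minimizer, so that $\hat Z=U\hat C$. By the first identity in (8), its gradient at $\bar C$ is
$$\delta_n^{-1}\bar C(\hat\Gamma^{-1}-\Gamma^{-1})+U^\top E,\qquad E_{i\ell}=\bar s_i\mathbb 1\{i\in I_\ell\}+M'_{\hat V_{\ell\ell}}(\bar Z_{i\ell},y_i)\mathbb 1\{i\in\hat I_\ell\}.$$

By Proposition C.1(c), the entries with $i\in I_\ell\cap\hat I_\ell$ and $y_i=y_i^\circ$ contribute $o_{\mathbb P}(n)$ to $\|E\|_F^2$. There are $o_{\mathbb P}(n)$ other nonzero entries. By Lemma A.1(c), each is at most
$$c\big(1+|\bar s_i|+\|\bar Z_i\|+\|Z_i\|+|s(Z_{i\Psi_i},y_i)|\big),$$
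with $\bar s_i=0$ on $I_0$. These bounds have bounded fourth moments. By Cauchy–Schwarz, these entries also contribute $o_{\mathbb P}(n)$.

The gradient thus has squared norm $o_{\mathbb P}(n)$, and strong convexity gives $\|\hat Z-\bar Z\|_F^2=o_{\mathbb P}(n)$. Now (14) follows from Proposition C.1(a). The same fourth moment bound accounts for the rows in $\hat I_0\triangle I_0$.

**Step 2: the walk.** Let $\mathcal F$ be generated by $P$, $U_P$, $y_P$ and $C$. It determines the pilot, the windows and $\hat V$. Since $\hat I_0$ is disjoint from $P$, rotating $U_{\hat I_0}$ from the left preserves the law given $\mathcal F$. It also leaves $\hat C$ unchanged. So $[\hat Z,Z-\hat Z]_{\hat I_0}$ is conditionally rotation invariant. The responses in $\hat I_0$ have not been used, and they are drawn independently given $Z$.

Condition on $\mathcal F$ and on the Gram matrix in (14). The distance from $P$ to the change points tends to infinity in probability, because the offset is uniform. By passing to subsequences, we may assume that this and all earlier convergences hold almost surely.

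By Lemma A.2, the pairs $(\hat Z_i,Z_i-\hat Z_i)$ within any fixed distance of the change points converge to i.i.d. $\mathsf N(0,\operatorname{diag}(\Gamma-V,V))$ vectors. By Lemma A.1(a) and continuity of $f_v(y\mid\omega)$ in $(v,\omega)$, the steps $\hat\xi_{\eta_\ell+i}$ converge jointly to the $\xi_{\ell,i}$.

Within each half of a window, the steps are exchangeable. They have bounded second moments by Lemmas A.1(d) and A.2, so Lemma A.3 applies. For large $n$, at most half of the first $k$ indices on either side of $\eta_\ell$ belong to $P$, for every $k$. Hence there is $t>0$ such that
$$\hat\Pi_\ell(\eta_\ell+u)\le e^{-t|u|}\,\hat\Pi_\ell(\eta_\ell)\quad\text{for all }|u|\ge k_0,$$
with a limiting probability that tends to one as $k_0\to\infty$. This upgrades the finite-dimensional convergence to convergence in $\ell^1$. ∎

### D.3 A least favourable covariance

The next lemma uses triangular matrices, a device that goes back to James and Stein (1961). The variances of the signal coordinates are chosen to cancel the distortion caused by the triangular factor.

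**Lemma D.2.** *Let $\delta>1$ and $t>0$. There are a constant $\kappa$ and a prior on $(\Sigma,B)$ such that $\Gamma_n=\Gamma+O_{\mathbb P}(n^{-1/2})$, and $\Sigma$ has condition number at most $\kappa$ with probability tending to one. Moreover, $XB=UC$ for a uniform $p$-frame $U$ that is independent of a pair $(C,\mathcal T)$ with the following properties.*

*(i) The law of $(X,XB)$ is within $o(1)$ in total variation of that of $(X',UC)$, where $X'$ is generated from $(U,\mathcal T)$ and independent randomness.*

*(ii) $\operatorname{KL}(\operatorname{law}(C)\|\nu_0)=O(1)$ and $\mathbb E\operatorname{KL}(\operatorname{law}(C\mid\mathcal T)\|\nu_0)\le tn+O(1)$.*

*Proof.* **The prior.** Fix a large integer $\tau$, and split the coordinates into $\tau$ consecutive blocks of nearly equal size. Put $c_1=(1-\delta^{-1/2})/2$, and define recursively
$$\tau_b=\frac{\tau}{c_1}\Big(1+3\sum_{b'<b}\tau_{b'}\Big),\qquad b\in[\tau].$$
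Let $\mathcal N$ be strictly block upper triangular. Above the diagonal, its $b$th block column is $\tau_bN_b$, where $N_b$ has i.i.d. $\mathsf N(0,1/n)$ entries. Put $A=(I-\mathcal N)^{-1}=\sum_{j<\tau}\mathcal N^j$ and $\Sigma=A^\top A$. By (F2), all $\|N_b\|\le3$ with high probability. On that event, $\|A\|$ and $\|A^{-1}\|$ are bounded.

Put $B=A^{-1}\tilde B$. Here $\tilde B$ is independent of $A$ and has independent rows $\tilde B_j\sim\mathsf N(0,\varsigma_j\Gamma)$, with
$$\varsigma_j=\frac{n^2(n-p)}{p(n-j)(n-j+1)}.$$
The $\varsigma_j$ are bounded above and below, and telescoping gives $\sum_{k>j}\varsigma_k=\frac{n^2(p-j)}{p(n-j)}$. Hence
$$\sum_j\varsigma_j=n,\qquad\frac{n-j+1}n\,\varsigma_j+\frac1n\sum_{k>j}\varsigma_k=\delta_n.\tag{15}$$
The first identity gives $\Gamma_n=\tilde B^\top\tilde B/n=\Gamma+O_{\mathbb P}(n^{-1/2})$.

The matrix $XA^{-1}$ has i.i.d. $\mathsf N(0,1/n)$ entries. Let $UT$ be its QR decomposition. By Bartlett's theorem, $U$ is uniform and independent of $T$. The entries of $T$ are independent, with $nT_{jj}^2\sim\chi^2_{n-j+1}$ and $T_{jk}\sim\mathsf N(0,1/n)$ for $k>j$. With $C=T\tilde B$ and $F=TA$, we have $XB=UC$ and $X=UF$.

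Let $\mathcal T$ consist of the diagonal blocks of $T$, together with its other entries observed in independent $\mathsf N(0,\tau^2/n)$ noise.

**Proof of (i).** We have $F=T+F\mathcal N$. So $F$ has the same diagonal blocks as $T$, and
$$F_{<b,b}=T_{<b,b}+\tau_bF_{<b,<b}N_b.$$
Given $T$ and the earlier block columns, the noise in this formula has i.i.d. Gaussian columns with covariance $\tau_b^2F_{<b,<b}F_{<b,<b}^\top/n$. Also $F_{<b,<b}=T_{<b,<b}(I-\mathcal N_{<b,<b})^{-1}$. By (F2) and the choice of $\tau_b$, this covariance is at least $\tau^2I/n$ for every $b$, with high probability.

Define $F'$ by the same recursion, but raise any smaller eigenvalue of the noise covariance to $\tau^2/n$. Then $(T,F)$ and $(T,F')$ are within $o(1)$ in total variation. The matrix $F'$ can be generated from $\mathcal T$ by adding further Gaussian noise, one block column at a time. Take $X'=UF'$.

**Proof of (ii).** Given $\mathcal T$, the entries $T_{jk}$ with $k>j$ are independent $\mathsf N(\bar T_{jk},\theta_{jk}/n)$. Here $\theta_{jk}=0$ within a block and $\theta_{jk}=\tau^2/(1+\tau^2)$ otherwise. Also $\mathbb E\bar T_{jk}^2=(1-\theta_{jk})/n$, and $n^{-1}\sum_{k>j}(1-\theta_{jk})\le2/\tau$.

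Condition further on the rows of $\tilde B$ and $T$ with index above $j$. These determine the corresponding rows of $C$. Then $C_j\sim\mathsf N(\mu_j,\Upsilon_j)$, with
$$\mu_j=\sum_{k>j}\bar T_{jk}\tilde B_k,\qquad\Upsilon_j=T_{jj}^2\,\varsigma_j\Gamma+\frac1n\sum_{k>j}\theta_{jk}\tilde B_k\tilde B_k^\top.$$
By (15), with constants independent of $\tau$,
$$\mathbb E\|\mu_j\|^2\le c/\tau,\qquad\big(\mathbb E\|\Upsilon_j-\delta_n\Gamma\|^4\big)^{1/2}\le c\,(\tau^{-2}+n^{-1}),\qquad\mathbb E\|\Upsilon_j^{-1}\|^2\le c.$$

The inequality $x-1-\log x\le(x-1)^2/x$ gives
$$\operatorname{KL}\big(\mathsf N(\mu_j,\Upsilon_j)\|\mathsf N(0,\delta_n\Gamma)\big)\le c\big(\|\mu_j\|^2+\|\Upsilon_j^{-1}\|\,\|\Upsilon_j-\delta_n\Gamma\|^2\big).$$
Sum over $j$, using the chain rule and convexity of the divergence. This gives $\mathbb E\operatorname{KL}(\operatorname{law}(C\mid\mathcal T)\|\nu_0)\le c\,(n/\tau+1)$, and we take $\tau\ge c/t$.

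For the first bound, repeat the calculation with only the diagonal entries of $T$ revealed. Then $\theta_{jk}=1$ and $\mu_j=0$, so each row contributes $O(1/n)$. ∎

### D.4 A local Bayes bound

**Proposition D.3.** *Fix one of the losses (L1)–(L3) and an integer $k$. Let $\eta^0/n\to\alpha$ and $\eta=\eta^0+u$, with $u$ uniform on $\{0,\dots,k\}^d$.*

*(a) If $\chi=0$ and $\Sigma^{1/2}B\sim\nu_0$, then the lower limit of the Bayes risk is at least $R_k(V_0)$.*

*(b) If $\chi=1$, then for every $t'>0$ there is a prior on $(\Sigma,B)$ under which $\Theta_n$ has probability tending to one and the lower limit of the Bayes risk is at least $R_k(V_0)-t'$.*

*Proof.* Fix $\theta\in(0,1)$. Give the statistician $\lceil\theta n\rceil$ additional covariate vectors without responses. This cannot increase the Bayes risk. After rescaling $\Sigma$, we have the same model with $n'=n+\lceil\theta n\rceil$ rows. For $\chi=0$, the prior is again the Gaussian prior of Appendix C, and we let $\mathcal T$ be trivial. For $\chi=1$, we use the prior of Lemma D.2 for $n'$ rows. By part (i) of that lemma, we may replace $X$ by $(U,\mathcal T)$ at a cost of $o(1)$.

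Let $I=\bigcup_\ell\{\eta_\ell^0,\dots,\eta_\ell^0+k-1\}$. Outside $I$, segment membership does not depend on $u$. Let $I_0$ consist of $I$ and the additional rows, and let $I_\ell$ be the rest of segment $\ell$. The available data are $(\mathcal D,\mathcal T,y_I)$, and $(\mathcal D,\mathcal T,Z)$ is independent of $u$. The relevant solution of (2) is
$$V'=V\big(\Gamma,w^0/(1+\theta),(1+\theta)\delta\big).$$

Let $\bar Z$ be the posterior mean computed under $\nu_0$. By Lemma D.2(ii), the joint law of $(C,\mathcal D)$ has bounded divergence from its law under $\nu_0$, and is therefore contiguous to it. So Proposition C.1(a,b), read as statements about the $\nu_0$-posterior, remain true. By Lemma A.2, the rows of $\bar Z_I$ converge to i.i.d. $\mathsf N(0,\Gamma-V')$ vectors.

We next compare the true posterior of $C$ given $(\mathcal D,\mathcal T)$ with the $\nu_0$-posterior given $\mathcal D$. For $\chi=0$, they coincide. For $\chi=1$, the chain rule and Lemma D.2(ii) bound their expected divergence by $tn'+O(1)$. By (F1), they admit a coupling $(C,C')$ with $\mathbb E\|C-C'\|_F^2\le c\,(tn+1)$.

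Neither posterior depends on $U_{I_0}$, so we may choose the coupling not to depend on it either. The rows of $U_{I_0}$ are then exchangeable given $(C,C')$. Since $\|U\|=1$,
$$\mathbb E\|U_I(C-C')\|_F^2\le\frac{|I|}{|I_0|}\,\mathbb E\|C-C'\|_F^2\le\frac{ckt}\theta+o(1).$$

Now consider the experiment in which, given $(\mathcal D,\mathcal T,u)$, the responses in $I$ are drawn independently from $f_{V'_{\ell\ell}}(\cdot\mid\bar Z_{i\ell})$, with $\ell=\Psi_i$. By the last display, Proposition C.1(b) and Lemma A.1(a), it is within $c\sqrt{kt/\theta}+o(1)$ of the true experiment in total variation.

Given $\bar Z_I$, its Bayes risk is a bounded continuous function of $(\bar Z_I,V')$. So its Bayes risk converges to $R_k(V')$, and $R_k$ is continuous. Choose $\theta$ small and then $t$ small. ∎

### D.5 Proofs of Theorems 2, 3 and 4

Theorem 1 holds along every sequence of parameters in $\Theta_n$. With Lemma B.1(c), it gives, for each of the three losses,
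$$\sup_{\Theta_n}\big|\mathbb E\varrho(b(\hat\Pi),\eta)-R(V_\epsilon)\big|\to0.\tag{16}$$
Proposition 1 and Lemma B.1(a) give $R(V_\epsilon)\to R(V_0)$ as $\epsilon\to0$. Proposition D.3 and Lemma B.1(d) give
$$\liminf_n\ \inf_{\check b}\ \sup_{\Theta_n}\mathbb E\varrho(\check b,\eta)\ge R(V_0).\tag{17}$$

**Proof of Theorem 2.** Combine these three statements for (L1). ∎

**Proof of Theorem 3.** (a) Let $F$ be the distribution function of $\Pi_{V_\epsilon}(0)$, which is continuous by Lemma B.1(b). By Lemma B.1(a) and Pólya's theorem, its plug-in estimate converges uniformly in probability. Hence $F(\hat\lambda)\to\vartheta$. By Theorem 1, $F(\hat\Pi(\eta))$ is asymptotically uniform. So $\mathbb P(\hat\Pi(\eta)>\hat\lambda)\to1-\vartheta$.

(b) This follows from Theorem 1, Lemma B.1(a,c) and the bound $|\hat{\mathcal S}_\lambda|\le1/\lambda$.

(c) Replacing a set larger than $1/\lambda$ by the empty set lowers $\mathbb 1\{\eta\notin\mathcal S_n\}+\lambda|\mathcal S_n|$. So (17) for (L2) applies to all sets. By Lemma B.1(c),
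$$R(V_0)=1-\operatorname{cover}_\lambda(V_0)+\lambda\operatorname{size}_\lambda(V_0).$$
Subtracting the assumed bound on miscoverage gives the claim. ∎

**Proof of Theorem 4.** Use the loss (L3). Since $\Pi_n^*$ is the conditional mean of $\mathbb 1_\eta$,
$$\mathbb E\|\hat\Pi-\Pi_n^*\|_2^2=\mathbb E\varrho(\hat\Pi,\eta)-\mathbb E\varrho(\Pi_n^*,\eta).\tag{18}$$
Couple the priors over $n$ so that $\Gamma_n\to\Gamma$ and $\eta/n\to\alpha$ almost surely, with $\alpha$ uniform on the simplex. Then $V_\epsilon$ is a function of $\alpha$.

The event that some spacing of $\alpha$ is at most $2\epsilon$ has probability $O(\epsilon)$. Off this event, Theorem 1 applies conditionally on $(B,\eta)$. By dominated convergence,
$$\limsup_{\epsilon\to0}\ \limsup_n\ \mathbb E\varrho(\hat\Pi,\eta)\le\mathbb ER(V_0).$$

For the other term, tile $\mathbb Z^d$ with boxes of side $k+1$, and reveal the box that contains $\eta$. Proposition D.3(a) and Fatou's lemma give $\liminf_n\mathbb E\varrho(\Pi_n^*,\eta)\ge\mathbb ER_k(V_0)$. Letting $k\to\infty$ shows that (18) vanishes in the iterated limit.

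Finally, for every integer $r$,
$$\|\hat\Pi-\Pi_n^*\|_1\le2\,\hat\Pi\{j:\|j-\eta\|_\infty>r\}+2(2r+1)^{d/2}\|\hat\Pi-\Pi_n^*\|_2.$$
In the iterated limit, the first term has mean $2\,\mathbb E\,\Pi_{V_0}\{\|u\|_\infty>r\}$. This vanishes as $r\to\infty$. ∎

### D.6 Proof of Proposition 2

(a) Lemma D.1 applies. Let $\Omega\succ0$ be the limit of $\hat\Omega$, and put $t=(e_\ell-e_{\ell+1})^\top\Omega(e_\ell-e_{\ell+1})/4>0$.

The sets $\hat I_\ell$, $\hat I_{\ell+1}$ and the two halves of $W_\ell$ each differ from a deterministic interval in $o_{\mathbb P}(n)$ indices. Such a change moves $\phi_A$ by $o_{\mathbb P}(n^{-1/2})$, and $\|H\|=O_{\mathbb P}(1)$. So (13) shows that the average of $\hat\xi_i$ tends to $2t$ over the left half and to $-2t$ over the right half. The averages of $\hat\xi_i^2$ are $O_{\mathbb P}(1)$.

As in Step 2 of Section D.2, the steps in each half are exchangeable given $\mathcal F$. Condition also on their unordered values, and take running averages starting from $\eta_\ell$. These form a reverse martingale. By Doob's inequality, the probability that one of them, over $k\ge k_0$ steps, deviates from the overall average by more than $t$ is $O_{\mathbb P}(1)/(k_0t^2)$.

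Off this event, the walk lies below its value at $\eta_\ell$ from $k_0$ steps onward. With high probability, no pilot index lies within $k_0$ of $\eta_\ell$. Letting $k_0\to\infty$ proves the claim.

(b) Let $N$ be a standard Gaussian $n\times(p-n)$ matrix, and put
$$A=\begin{pmatrix}I_n&\tau N\\0&I_{p-n}\end{pmatrix},\qquad\Sigma=A^\top A,\qquad B=A^{-1}\tilde B.$$
Here $\tilde B$ is supported on the last $p-n$ rows, with $\tilde B^\top\tilde B=n\Gamma$.

Write $XA^{-1}=[G_1,G_2]$, with $G_1$ square. Then $XB$ depends only on $G_2$, while
$$X=\big[G_1,\ G_1(\tau N+G_1^{-1}G_2)\big].$$
As $\tau\to\infty$, a fixed shift changes the law of $\tau N$ by a vanishing amount in total variation. So $(X,y)$ approaches a pair in which $X$ is independent of $y$.

By hypothesis, the law of $y$ is the same for $\eta_\ell=k$ and for $\eta_\ell=k'$. The two mixtures are therefore arbitrarily close in total variation, and Le Cam's two-point bound gives the claim. In the logistic and probit models, $y_i$ is Bernoulli$(1/2)$ in every segment, by symmetry of $x_i$. ∎
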